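# The Price of Tolerance under a Memory Constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study tolerant distribution testing over $\{1,\dots,n\}$ when samples arrive one at a time and the tester keeps only $M$ bits between them. For $\mathrm{poly}(\log n/\varepsilon_1)\le M\le n$ and $\varepsilon_1\le c\varepsilon_2$, telling $\varepsilon_1$-close from $\varepsilon_2$-far takes
$$\Theta\left(\frac{n}{\log M}\cdot\max\left\{\frac{\varepsilon_1}{\varepsilon_2^2},\Big(\frac{\varepsilon_1}{\varepsilon_2^2}\Big)^2\right\}\right)$$
samples, for both identity and equivalence testing. The logarithm in the well-known $n/\log n$ bound is therefore the logarithm of the memory, and sample-optimal testers need $n^{\Omega(1)}$ bits.

We prove the same law for entropy estimation, answering a question of Acharya, Bhadane, Indyk and Sun. For very small memory we prove, up to one logarithmic factor, a conjecture of Aliakbarpour, McGregor, Nelson and Waingarten. We also give a nearly tight memory lower bound for non-tolerant equivalence testing. Our main tool lets one replace the domain size by the memory size in moment-matching lower bounds.

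## 1 Introduction

How much of its sample does a statistical test have to remember? We consider this question for tests that must accept approximate agreement with the null hypothesis.

> **Tolerant identity testing with $M$ bits.** A distribution $q$ on $[n]$ is known. Independent samples of an unknown $p$ arrive one at a time, and at most $M$ bits are kept from one sample to the next. Decide, with probability at least $4/5$, whether $\|p-q\|_1\le\varepsilon_1$ or $\|p-q\|_1\ge\varepsilon_2$.

> **Tolerant equivalence testing with $M$ bits.** The task is the same, but $q$ is also unknown. At each step the tester chooses which distribution to sample.

With unlimited memory and constant parameters, both problems take $\Theta(n/\log n)$ samples [VV11a, VV11b]. Canonne, Jain, Kamath and Li [CJKL22] found the dependence on the parameters. Writing $\rho=\varepsilon_1/\varepsilon_2^2$, they showed that tolerance adds between $\Omega(\frac n{\log n}\max\{\rho,\rho^2\})$ and $O(n\max\{\rho,\rho^2\})$ samples to the non-tolerant cost.

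A logarithmic saving over the empirical estimator is also possible for entropy and many related quantities [VV11a, JVHW15, WY16]. The estimators that achieve it combine collision counts with large alternating coefficients. Acharya et al. [ABIS19] asked, for entropy, whether the saving can be had in polylogarithmic memory. The lower bound inherited from non-tolerant testing, roughly $n/M$ [DGKR19], says nothing about this once $M\ge\log^2 n$.

### 1.1 Results and Techniques

Throughout, $c$ and $C$ denote sufficiently small and sufficiently large absolute constants, and $n\ge C$.

**Theorem 1 (Tolerant testing).** *Let $0<\varepsilon_1\le c\varepsilon_2$, $\varepsilon_2\le c$ and $(\log n/\varepsilon_1)^C\le M\le n$. With $M$ bits, the sample complexity of tolerant identity testing and of tolerant equivalence testing is*
$$\Theta\Big(\frac n{\log M}\max\{\rho,\rho^2\}\Big).$$
*Estimating $\|p-q\|_1$ to within $\varepsilon_1$ takes $\Theta(n/(\varepsilon_1^2\log M))$ samples. The lower bounds hold for uniform $q$.*

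For constant parameters, polylogarithmic memory in this range thus gives $\Theta(n/\log\log n)$ samples. Each further constant-factor gain requires raising the memory to a power.

**Theorem 2 (Entropy).** *Let $1/n\le\varepsilon\le c$ and $C\log n\le M\le n$. The sample complexity of estimating the Shannon entropy to within $\varepsilon$ with $M$ bits is*
$$\Omega\Big(\frac n{\varepsilon\log M}+\frac n{\varepsilon^2M}\Big)\quad\text{and}\quad O\Big(\frac n\varepsilon+\frac{n\log^3n}{\varepsilon^2M}\Big).$$
*If $M\ge(\log n/\varepsilon)^C$, it is $\Theta(n/(\varepsilon\log M))$.*

The first term answers the question of [ABIS19] in the negative. Aliakbarpour et al. [AMNW22] used $O(1)$ words and $(n/\varepsilon^2)\,\mathrm{polylog}(1/\varepsilon)$ samples, and conjectured that this is optimal up to $\mathrm{polylog}(1/\varepsilon)$ factors. The second term proves their conjecture up to the word length.

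**Theorem 3 (Equivalence testing with little or no tolerance).** *Let $0\le\varepsilon_1<\varepsilon_2\le c$ and $M\ge C\log n$. Equivalence testing with $M$ bits needs $\Omega(\min\{n,\ n/(\varepsilon_2^2\sqrt M)\})$ samples. Conversely, $O(s)$ samples suffice whenever*
$$s:=C\Big(n\rho+\frac{n^{2/3}}{\varepsilon_2^{4/3}}+\frac{n\sqrt{\log n}}{\varepsilon_2^2\sqrt M}\Big)\le n.$$

The lower bound shows that the non-tolerant tester of [DGKR19] is optimal up to $\sqrt{\log n}$ whenever it is sublinear.

Finally, a single algorithm is nearly optimal for a whole class of problems.

**Theorem 4 (All additive properties).** *Let $F(p)=\sum_i\varphi(p_i)$, where $\varphi$ is 1-Lipschitz and $\varphi(0)=0$. Suppose $F$ can be estimated to within $\varepsilon\in[1/n,1]$ from $m$ samples with $M$ bits, where $\log n\le M\le n$. Then Algorithm 1, with a suitable statistic and $K\le M(\log n/\varepsilon)^C$ counters, estimates $F$ to within $O(\varepsilon)$ from $O(m+K)$ samples.*

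All results concern a single pass. The constant-factor bounds need the stated lower bound on $M$, and we do not determine the complexity of identity testing below it.

**Overview of our techniques.** Our main algorithm samples the terms of a statistic $\sum_i h(N_i)$, where $N_i$ counts symbol $i$. Its memory is governed by how much one sample can change $h$. We show that a sensitivity of $e^{O(L)}$ reduces the bias as much as multiplying the sample size by $L$ would.

A standard lower bound chooses two priors for each $p_i$ whose count distributions are $\eta$-close. It then bounds the total advantage by $n\eta$. We replace this factor $n$ by roughly $\sqrt M$.

The reason is that the two priors have equal means. A new arrival is then informative only in combination with the history of its symbol. The histories are independent, so the memory holds at most $M$ bits about all of them together. A martingale identity converts this into a bound on the advantage.

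### 1.2 Related Work

Sample–memory tradeoffs for distribution testing were studied in [CLM10, DGKR19, CY24], and for frequency moments and the needle problem in [CMVW16, LZ23]. To our knowledge, no earlier lower bound separates polylogarithmic from polynomial memory for tolerant testing or entropy estimation. See [KMWB25] for tolerant testing in Gaussian and nonparametric models without memory constraints.

Algorithm 1 is the estimator of Alon, Matias and Szegedy [AMS99]. Estimators of low sensitivity appear in [ADOS17, HS21], and the smoothing in Lemma 6 is akin to the filtered $P$-functions of quantum optics [KV10].

The priors in Section 3.2 streamline those of [CJKL22], and the entropy priors follow [WY16]. The statistic and hard instance for Theorem 3 come from [CDVV14]. Bounding the information a memory state holds about independent coordinates is the method of [DGKR19]. Theorem 4 is a streaming analogue of the optimality of linear estimators [VV11b].

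### 1.3 Preliminaries

In the lower bounds, an algorithm may use unlimited computation, the index of the current sample, and a read-only random string.

A *Poisson stream* assigns a rate $x_{i,a}\ge0$ to each symbol $i$ and *color* $a$, with one color for each sampled distribution. The pairs $(i,a)$ arrive as independent Poisson processes during the time interval $[0,1]$. We write $N_i$ for the vector of counts of symbol $i$. An *$M$-bit automaton* has at most $2^M$ states and makes a deterministic transition at each arrival. Its *advantage* between two priors on the rates is the difference of its acceptance probabilities.

If every color has total rate at least $100m$, an $m$-sample algorithm can be run on the stream by skipping arrivals of an unwanted color. By Markov's inequality it finishes with probability at least $0.99$. Fixing its random string and adding a sample counter gives the following.

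> **Reduction.** Suppose two priors produce, each with probability at least $0.96$, total rates at least $100m$ and normalized rates that form a yes-instance and a no-instance, respectively. Then an $m$-sample, $M$-bit algorithm yields an automaton with $M+O(\log m)$ bits and advantage at least $1/2$.

In all our uses $\log m=O(M)$. We also need the following consequence of [JHW18, Lemma 32], which is restated in [CJKL22].

> **Fact.** Suppose $U,U'$ take values in $[u^2,v^2]$, where $0\le u\le v\le u+\sqrt L/6$, and share their first $L$ moments. Then $\mathrm{TV}(\mathbb E\,\mathrm{Poi}(U),\mathbb E\,\mathrm{Poi}(U'))\le2^{-L}$.

## 2 Algorithms for Testing with Bounded Memory

**Algorithm 1.** The inputs are $r\le4$ distributions (colors), numbers $s\ge1$ and $K$, and a statistic $h:\mathbb N^r\to\mathbb R$ with $h(0)=0$.

1. Draw an independent $\mathrm{Poi}(s)$ sample size for each color, and let $\ell$ be their sum. Draw $K$ independent uniform positions in $[\ell]$.
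2. Read the samples. At each chosen position, store the symbol and its color, and count the later occurrences of that symbol in each color.
3. For each chosen position, compute $h$ of the counts including that position, minus $h$ of the counts excluding it. Output $\ell/s$ times the average.

The *sensitivity* of $h$ is the largest change caused by increasing one argument by one.

**Lemma 5.** *If $h$ has sensitivity $\Lambda$, the output has mean $\frac1s\sum_i\mathbb Eh(N_i)$ and variance $O(\Lambda^2/K+\Lambda^2/s)$.*

Accuracy $\xi$ therefore needs $K=O(\Lambda^2/\xi^2)$, provided $s\ge K$. We abort if a Poisson sample size exceeds $C$ times its mean, so the memory is $O(K\log(ns))$.

To design $h$, fix a rotation-invariant random vector $Z\in\mathbb R^2$ with all moments finite, whose characteristic function vanishes outside the unit disc. For example, take a density proportional to the squared Fourier transform of a smooth radial bump of radius $1/2$. For $x\ge0$ put
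$$\tilde x=\big|\sqrt x\,e_1+Z/\sqrt L\big|^2=x+2\sqrt{x/L}\,Z_1+|Z|^2/L. \tag{1}$$

**Lemma 6.** *There is a function $k(j,t)$ with $|k|\le2e^{L/8}$ such that, for every $x\ge0$, the density of $\tilde x$ is $t\mapsto\mathbb Ek(\mathrm{Poi}(x),t)$.*

In particular, $\widehat F(j,t)=\int_0^tk(j,u)\,du$ is an unbiased estimator of the distribution function $F_x(t)$ of $\tilde x$. Both lemmas are proved in Section 2.3.

### 2.1 Analysis for tolerant testing

**Upper bound of Theorem 1.** It suffices to treat equivalence testing. Let
$$L=\ln M,\qquad s=C_0\frac nL\max\{\rho,\rho^2\},\qquad s'=s+\frac nL\le\frac{2s}{\varepsilon_1}.$$
By mixing in internally generated uniform samples, we obtain rates $x_i=sp_i+1/L$ and $y_i=sq_i+1/L$. Each has total $s'$, and only $O(s)$ true samples are used.

Use two colors for each distribution, with counts $X,X'$ and $Y,Y'$. For $B=C\varepsilon_1^{-4}$, define
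$$h=\int_0^{B^2}\big(\widehat F(X,t)-\widehat F(Y,t)\big)\big(\widehat F(X',t)-\widehat F(Y',t)\big)\,dt+\big|(X-B)_+-(Y-B)_+\big|.$$
Its sensitivity is $O(B^6e^{L/4})$. We have
$$\mathbb E\big|(X-B)_+-(x-B)_+\big|=O(x/\sqrt B). \tag{2}$$
Indeed, for $x\ge B/2$ the left side is at most $\sqrt x$. For $x<B/2$, use $(X-B)_+\le(X-x)^2/(4(B-x))$. Hence $\mathbb Eh$ is within $O((x+y)/\sqrt B)$ of
$$D(x,y)=\int_0^{B^2}(F_x-F_y)^2\,dt+\big|(x-B)_+-(y-B)_+\big|,$$
whose first term is a truncated Cramér distance. We claim that for $x\ge y\ge1/L$,
$$\frac{c\,(x-y)^2}{(x-y)+\sqrt{x/L}}\le D(x,y)\le C_1(x-y). \tag{3}$$

Couple $\tilde x$ and $\tilde y$ through the same $Z$. By (1), $\mathbb E(\tilde x-\tilde y)=x-y$ and $|\tilde x-\tilde y|\le(x-y)(1+|Z|)$. The upper bound follows from $\int(F_x-F_y)^2\le\mathbb E|\tilde x-\tilde y|$.

For the lower bound, if $x>2B$ then the second term of $D$ is at least $(x-y)/2$. Otherwise, choose a constant $A$ with $\mathbb E[(1+|Z|)\mathbf 1_{|Z|>A}]\le1/2$. When $|Z|\le A$, both $\tilde x$ and $\tilde y$ lie in a fixed interval $I\subset[0,B^2]$ of length $O(x-y+\sqrt{x/L})$. Let $\pi$ be the projection onto $I$. Since $t-\pi(t)$ is 1-Lipschitz and vanishes on $I$,
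$$\int_I(F_y-F_x)\,dt=\mathbb E[\pi(\tilde x)-\pi(\tilde y)]\ge(x-y)/2.$$
Cauchy–Schwarz on $I$ gives (3).

If $\|p-q\|_1\le\varepsilon_1$, then $\sum_iD(x_i,y_i)\le C_1s\varepsilon_1$. If $\|p-q\|_1\ge\varepsilon_2$, then (3) and Cauchy–Schwarz give
$$\sum_iD(x_i,y_i)=\Omega\left(\frac{s^2\varepsilon_2^2}{s\varepsilon_2+\sqrt{ns/L}+n/L}\right).$$
This exceeds $(C_1+6)s\varepsilon_1$ when $C_0$ and $\varepsilon_2/\varepsilon_1$ are large enough.

The total bias is $O(s'/\sqrt B)\le s\varepsilon_1$. It therefore suffices to estimate $\sum_i\mathbb Eh(N_i)$ to within $s\varepsilon_1$ and compare it with $(C_1+3)s\varepsilon_1$. By Lemma 5 this takes $K=\sqrt M\,\mathrm{poly}(1/\varepsilon_1)$. The assumption on $M$ gives $K\le cM/\log n\le s'$, as required.

To estimate the distance, use rates $sp_i$ and $sq_i$. Replace the integral in $h$ by
$$\int_0^B\big(\widehat F(X,t)+\widehat F(Y,t)-2\widehat F(X,t)\widehat F(Y,t)\big)\,dt.$$
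Its mean is $\mathbb E|\min(\tilde x,B)-\min(\tilde y,B)|$ with $\tilde x,\tilde y$ independent. By (1) and (2),
$$\mathbb Eh=|x-y|+O\big(\sqrt{(x+y)/L}+1/L+(x+y)/\sqrt B\big).$$
This remains true after subtracting $h(0)=O(1/L)$. Summing over $i$ shows that $s=Cn/(\varepsilon_1^2L)$ suffices. ∎

**Upper bound of Theorem 3.** Take $h=(X-Y)^2/(X+Y)-1$ with $h(0)=0$, which has sensitivity $O(1)$. Put $\lambda=x+y$. Conditioning on $X+Y$ gives
$$\mathbb Eh=\frac{(x-y)^2}{\lambda^2}(\lambda-1+e^{-\lambda})\in\Big[\frac{(x-y)^2}{2+\lambda},\ |x-y|\Big].$$
The mean output is thus at most $\varepsilon_1$ in the close case. In the far case it is at least $s\varepsilon_2^2/(4n)$, by Cauchy–Schwarz. Accuracy $s\varepsilon_2^2/(16n)$ suffices, and takes $K=O(n^2/(s^2\varepsilon_2^4))\le\min\{s,\ cM/\log n\}$. ∎

### 2.2 Analysis for entropy

**Large memory.** Let $L=\ln M$, $B=C/\varepsilon$, $s=Cn/(\varepsilon L)$ and $x_i=sp_i$. Then $H(p)=\ln s-\frac1s\sum_ix_i\ln x_i$. Write $x\ln x=g_1(x)+g_2(x)$, where
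$$g_1(x)=\big(x\ln(x/B)-x+B\big)\mathbf 1_{x\le B}.$$
Both parts are convex. Continued linearly beyond $s$, the function $g_2$ is $O(\log s)$-Lipschitz and has second derivative at most $1/B$. So $g_2(N)$ estimates $g_2(x)$ with bias at most $x/B$.

Put $v=\mathbb E|Z|^2/L$. By (1), $\mathbb E\tilde x=x+v$ and $\operatorname{Var}\tilde x=O(v(x+v))$. The Jensen gap of $g_1$ is at most that of $x\ln x$, so
$$0\le\mathbb Eg_1(\tilde x)-g_1(x+v)\le\operatorname{Var}\tilde x/\mathbb E\tilde x=O(v).$$
By Lemma 6, $h_L(j)=\int g_1(t)k(j,t)\,dt$ therefore estimates $g_1(x+v)$ with bias $O(v)$. Likewise $h_{L/2}$ estimates $g_1(x+2v)$. Since $0\le g_1''(t)\le1/t$, we also have
$$g_1(x)=2g_1(x+v)-g_1(x+2v)+O(v).$$

Thus $h=2h_L-h_{L/2}+g_2$ estimates $x\ln x$ with bias $O(1/L+x/B)$, and so does $h-h(0)$. The resulting bias for $H(p)$ is at most $\varepsilon/2$. The sensitivity is $O(B^2M^{1/8}+\log s)$, so Lemma 5 applies within $M$ bits.

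**Small memory.** We use the expansion $H(p)=\sum_{j\ge1}\mu_j/j$, where $\mu_j=\sum_ip_i(1-p_i)^j\le\min\{1,n/j\}$; see [Zha12]. The terms with $j>4n/\varepsilon$ total at most $\varepsilon/2$.

Let $K=\Theta(M/\log n)$. For each power of two $J\le4n/\varepsilon$, a round stores $\min(K,J)$ samples and then reads $2J$ more. Let $f_j$ be the fraction of stored samples whose symbol is absent from the first $j$ of these. Then $\mathbb Ef_j=\mu_j$. Absences of different symbols are negatively correlated, so for $J\le j<2J$,
$$\operatorname{Var}f_j\le\frac{\mu_j}{\min(K,J)}+\sum_ip_i^2(1-p_i)^j\le\frac{3n}{KJ}.$$
The same bound holds for the variance of $\sum_{J\le j<2J}f_j/j$.

Average this sum over $\lceil s/J\rceil$ independent rounds, and add over $J$. The variance is $O(n\log n/(Ks))$ and the number of samples is $O(s\log n+n/\varepsilon)$. Taking $s=Cn\log n/(K\varepsilon^2)$ completes the upper bounds of Theorem 2. ∎

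### 2.3 Proof of Lemmas 5 and 6

*Proof of Lemma 5.* The differences in step 3, summed over all $\ell$ positions, telescope to $\sum_ih(N_i)$. Given the samples, the output therefore has mean $\frac1s\sum_ih(N_i)$ and variance at most $\ell^2\Lambda^2/(s^2K)$. The Poisson Poincaré inequality gives $\operatorname{Var}\sum_ih(N_i)\le rs\Lambda^2$. ∎

*Proof of Lemma 6.* Let $\phi(|\xi|)$ be the characteristic function of $Z$. Fourier inversion in polar coordinates gives the density of $\tilde x$ as
$$\frac12\int_0^{\sqrt L}J_0(\omega\sqrt x)\,J_0(\omega\sqrt t)\,\phi(\omega/\sqrt L)\,\omega\,d\omega,$$
where $J_0$ is the Bessel function. For $u\ge0$, the Laguerre polynomials satisfy [Sze75, (5.1.16) and (7.21.3)]
$$\sum_{j\ge0}e^{-x}\frac{x^j}{j!}\,\mathcal L_j(u)=J_0(2\sqrt{xu}),\qquad|\mathcal L_j(u)|\le e^{u/2}.$$
Define $k(j,t)$ by replacing $J_0(\omega\sqrt x)$ in the integral with $\mathcal L_j(\omega^2/4)$. Then $|k|\le\frac12\int_0^{\sqrt L}\omega e^{\omega^2/8}\,d\omega\le2e^{L/8}$. ∎

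## 3 Lower Bounds for Testing with Bounded Memory

### 3.1 Moment matching against an automaton

All our lower bounds rest on one inequality. Write $D_aS(N)=S(N+e_a)-S(N)$.

**Lemma 7.** *Fix the rates of a Poisson stream and the initial state of an $M$-bit automaton, and let $W$ be its final state. Suppose that functions $S_i$ satisfy, for all $i$ and $a$,*
$$\mathbb ES_i(N_i)=0,\qquad\mathbb E[S_i(N_i)N_{i,a}]=0,\qquad\sum_ax_{i,a}\|D_aS_i\|_\infty^2\le\alpha^2.$$
*Then $\mathbb E\big[\mathbb E[\sum_iS_i(N_i)\mid W]^2\big]\le2M\alpha^2$.*

The number of symbols does not appear. The lemma yields the following general theorem for streams with one color.

**Theorem 8 (Lifting).** *Let $U,U'\in[0,B]$ have equal means and satisfy $\mathrm{TV}(\mathbb E\,\mathrm{Poi}(U),\mathbb E\,\mathrm{Poi}(U'))\le\eta$. Put $R=\lceil2B+\log_2n+10\rceil$ and let $0<\gamma<1$.*

*Give at most $n$ symbols independent rates. Each is uniform on $\{1,\dots,R\}$ with probability $\gamma$. Otherwise it is distributed as $U$ under the first prior and as $U'$ under the second. Any other symbols have fixed rates. Then every $M$-bit automaton has advantage at most*
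$$17R^4\eta\sqrt M/\gamma+0.01.$$

We first derive Theorems 1–3, and prove these two statements in Sections 3.5 and 3.6.

### 3.2 Proof of the lower bound of Theorem 1

Let $L=\lceil C\log M\rceil$, $\tau=c_1\max\{\rho,\rho^2\}/L$ and $\delta=4\varepsilon_2\tau$, where $c_1$ is a small constant. Put $r=\sqrt L/12$ and
$$J=\{x\ge0:|\sqrt x-\sqrt\tau|\le r\},\qquad\Gamma=288\min\{L,\sqrt{L/\tau}\}.$$
Since $\min\{L\tau,\sqrt{L\tau}\}\le\sqrt{c_1}\,\rho$ and $\varepsilon_2^2\tau\le c_1$, we have
$$\delta^2\Gamma\le\varepsilon_1\tau/400,\qquad\delta\Gamma\le1/4,\qquad\delta\le\tfrac12\min\{\tau,r\sqrt\tau\}.$$

**The priors.** The distances from $\tau$ to the two ends of $J$ are each at least $2\delta$, and their product is at least $r^2\tau$. Also $|J|\ge r^2$. So the inequalities of Bernstein and Markov give, for polynomials $f$ of degree at most $L$,
$$|f'(x)|\le\Gamma\max_J|f|\qquad\text{whenever }|x-\tau|\le\delta.$$
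Consequently $\max_J|f|\le2\max_{J^*}|f|$, where $J^*=J\setminus(\tau-\delta,\tau+\delta)$.

By Hahn–Banach, the functional $f\mapsto\frac\delta4(f(\tau+\delta)-f(\tau-\delta))$ is represented by a signed measure $\kappa$ on $J^*$ of norm at most $\delta^2\Gamma$. Put $\sigma=\kappa/(x-\tau)$, which has norm at most $1/4$. Every polynomial $Q$ of degree at most $L$ with $Q(\tau)=0$ satisfies
$$\int Q\,d\sigma=\tfrac14Q(\tau+\delta)+\tfrac14Q(\tau-\delta).$$

Let $U$ have law $\sigma_+$. Let $U'$ have law $\sigma_-$ plus mass $1/4$ at each of $\tau\pm\delta$. In both cases put the remaining mass at $\tau$. Then $U$ and $U'$ share $L$ moments, $\mathbb E|U-\tau|\le\varepsilon_1\tau/400$, and $\mathbb E|U'-\tau|\le\delta$.

**Indistinguishability.** Apply the Fact and Theorem 8 with $B=\max J$, $\eta=2^{-L}$ and $\gamma=\varepsilon_1\tau/(400R)$. Both $R$ and $1/\gamma$ are polynomial in $L$, $\log n$ and $1/\varepsilon_1$. So every $O(M)$-bit automaton has advantage less than $1/2$.

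**Validity.** Let $p_i=x_i/\sum_jx_j$. Under the first prior, $\sum_i|x_i-\tau|\le n\tau\varepsilon_1/2$ with probability at least $0.99$. This implies $\|p-\mathrm{Unif}_n\|_1\le\varepsilon_1$.

Under the second prior, with probability at least $0.98$, we have $\sum_i|x_i-\tau|\le n\tau/2$ and at least $n/5$ symbols have each of the rates $\tau\pm\delta$. Pairing these symbols gives
$$\|p-\mathrm{Unif}_n\|_1\ge\frac n5\cdot\frac{2\delta}{3n\tau/2}\ge\varepsilon_2.$$

In both cases the total rate is at least $n\tau/2$. By the reduction, more than $n\tau/200$ samples are needed. The bound for distance estimation follows by taking $\varepsilon_2=\varepsilon_1/c$. ∎

### 3.3 Proof of the lower bounds of Theorem 2

We prove the first term when $M\ge1/\varepsilon$ and the second when $M\le c/\varepsilon^2$. Outside its own range, each term is dominated by the other.

**The first term.** Let $L=\lceil C\log M\rceil$. For $0<b\le1/2$ and $-L\le j<L$, put $\theta_j=\pi(j+b)/(2L)$. Let $V_b$ equal $\sin^2\theta_j$ with probability $\sin^2(L\theta_j)/(2L^2\sin^2\theta_j)$.

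These weights sample the Fejér kernel at $2L$ equally spaced points, a quadrature that is exact below degree $2L$. So they sum to one, and the first $L$ moments of $V_b$ do not depend on $b$.

We have $(j+b)^2\le L^2\sin^2\theta_j\le\frac{\pi^2}4(j+b)^2$. The weight of $j=0$ is at least $1/5$, and the others are $O(j^{-2})$. Hence
$$\mathbb E\ln(L^2V_b)\le\tfrac25\ln b+O(1),\qquad L^2V_{1/2}\ge1/4.$$
Fix a constant $b$ with $\mathbb E\ln V_{1/2}-\mathbb E\ln V_b\ge1$.

Multiply each of the two laws by $b^2/(L^2v)\le1$, put the remaining mass at zero, and scale the values by $L/36$. This gives $U,U'\in[0,L/36]$ with $L$ equal moments, mean $\Theta(1/L)$, and
$$\mathbb EU\ln U-\mathbb EU'\ln U'=\Omega(1/L).$$

Suppose $m=c_2n/(\varepsilon L)$ samples suffice. Apply the Fact and Theorem 8 to $n-1$ symbols with $\gamma=1/(RL)$, and give the last symbol rate $100m$. Here $R=O(\log n)$, so the advantage is less than $1/2$.

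Put $X=\sum_ix_i$ and $Y=\sum_ix_i\ln x_i$, so that $H(p)=\ln X-Y/X$. The mean $\bar X=100m+\Theta(n/L)$ of $X$ is the same under both priors. By Chebyshev's inequality, $X$ and $Y$ are within $n^{2/3}$ of their means with probability at least $0.99$. The entropies under the two priors then differ by
$$\frac{\Omega(n/L)-O(n^{2/3}\log n)}{\bar X}=\Omega(\min\{1,\varepsilon/c_2\}).$$
For small $c_2$ this exceeds $2\varepsilon$, contradicting the reduction.

**The second term.** Assume $n$ is even. As in [Pan08], group the symbols into pairs with rates $1+\sigma z_i$ and $1-\sigma z_i$, where the $z_i$ are independent uniform signs. We regard a pair as one symbol with two colors.

The entropy depends only on $\sigma$, and changes by more than $2\varepsilon$ between $\sigma=1/4$ and $\sigma=1/4+9\varepsilon$. Run the stream for $T=\lceil100m/n\rceil$ unit windows. We show that every $M$-bit automaton satisfies
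$$\Big|\frac d{d\sigma}\Pr[\text{accept}]\Big|=O(\sqrt{MT})\qquad\text{for }\sigma\in[1/4,1/2]. \tag{4}$$
This gives $T=\Omega(1/(M\varepsilon^2))$. When $M\le c/\varepsilon^2$ it forces $T\ge2$, and so $m=\Omega(n/(M\varepsilon^2))$.

Let $W_t$ be the state after window $t$, and let $Z_t$ be the derivative in $\sigma$ of the log-likelihood of that window given $z$. Put $\bar Z_t=\mathbb E[Z_t\mid z,W_{t-1},W_t]$. Given $z$, the states form a Markov chain. So the derivative in (4) equals $\mathbb E[\mathbf 1_{\rm accept}\sum_t\bar Z_t]$, and the $\bar Z_t$ are martingale differences. It suffices to prove $\mathbb E\bar Z_t^2=O(M)$.

Let $P_{z_i}$ be the law of the counts $N_i$ in this window, and let $\psi=\mathbf 1_{(1,0)}-\mathbf 1_{(0,1)}$. Write
$$Z_t=\sum_i\frac{\partial_\sigma P_{z_i}-z_i\psi}{P_{z_i}}(N_i)+\sum_iz_i\frac{\psi}{P_{z_i}}(N_i).$$
The signed measure $\partial_\sigma P_{z_i}-z_i\psi$ has zero mass and zero mean. Its density with respect to $P_{z_i}$ has sensitivity $O(1)$. By Lemma 7, applied given $z$ and $W_{t-1}$, the first sum contributes $O(M)$.

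The second sum is a correlation estimation problem, as in [HLPS19]. Generate the window as follows. Put each pair in a set $E$ independently with probability $\beta=e^{-2}$. For $i\in E$, let $N_i$ be $(1,0)$ or $(0,1)$ according to a fresh uniform sign $y_i$. For $i\notin E$, use the remaining part of $P_{z_i}$, which is a nonnegative measure because $\sigma\le1/2$.

The second sum is the conditional expectation of $(2/\beta)\langle z_E,y\rangle$ given $z$, $W_{t-1}$ and the window. By Jensen's inequality, we may use this variable instead and also condition on $E$.

Fix $E$ and the signs outside it. Given $W_{t-1}=w$, the pair $(y,W_t)$ is independent of $z_E$. Put
$$u=\mathbb E[y\mid W_{t-1},W_t],\qquad A_w=\mathbb E[uu^\top\mid W_{t-1}=w].$$
We must bound $\mathbb E\langle z_E,u\rangle^2=\mathbb E\,z_E^\top A_{W_{t-1}}z_E$.

Jensen's inequality gives $A_w\preceq I$. Pinsker's inequality and the independence of the $y_i$ give $\operatorname{tr}A_w\le2M$. For a standard Gaussian vector $g$,
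$$\mathbb Ee^{z_E^\top A_wz_E/4}=\mathbb Ee^{\langle A_w^{1/2}g,\,z_E\rangle/\sqrt2}\le\mathbb Ee^{g^\top A_wg/4}\le e^{\operatorname{tr}A_w/2}\le e^M.$$
There are at most $2^M$ states, so $\mathbb E\max_wz_E^\top A_wz_E\le8M$. This proves (4). ∎

### 3.4 Proof of the lower bound of Theorem 3

Let $\tau=1000m/n$ and $\delta=400\varepsilon_2$. We may assume $\tau\le1/4$. Independently, each symbol has rates $(1,1)$ with probability $\tau$. Otherwise it has rates $\tau(1+\delta z,1-\delta z)$ with probability $\theta$, for a uniform sign $z$, and rates $(\tau,\tau)$ with probability $1-\theta$.

With probability at least $0.99$, both total rates exceed $100m$. At $\theta=0$ we have $p=q$. At $\theta=1$, with probability at least $0.98$, each sign occurs at least $n/4$ times and the first color has total rate $X\le200n\tau$. Pairing opposite signs gives
$$\|p-q\|_1\ge\frac n4\cdot\frac{2\delta\tau}X\ge\varepsilon_2.$$

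Let $S$ be the difference between the count laws of a signed symbol and a $(\tau,\tau)$ symbol, divided by the count law of a $(1,1)$ symbol:
$$S(j,k)=e^{2-2\tau}\tau^{j+k}\big(\mathbb E_z(1+\delta z)^j(1-\delta z)^k-1\big).$$
The bracket vanishes for $j+k\le1$ and is at most $\delta^22^{j+k}$ in absolute value. So $\|S\|_\infty=O(\delta^2\tau^2)$. The two laws have equal means, so $S$ satisfies the orthogonality conditions of Lemma 7 at rates $(1,1)$.

Given the counts of a symbol, its arrival times do not depend on its rates. Therefore
$$\frac d{d\theta}\Pr[\text{accept}]=\frac{1-\tau}\tau\,\mathbb E\Big[\mathbf 1_{\rm accept}\sum_{i:\,x_i=(1,1)}S(N_i)\Big]=O(\delta^2\tau\sqrt M).$$
An advantage of $1/2$ forces $\tau=\Omega(1/(\varepsilon_2^2\sqrt M))$. ∎

### 3.5 Proof of Theorem 8

Interpolate by drawing each rate from the second prior with probability $\theta$ and from the first otherwise. For fixed $\theta$, let $G(j)=\sum_i\Pr[\text{accept}\mid N_i=j]$, summed over the symbols with random rates. These conditional probabilities are unchanged if we also condition on $x_i$.

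Let $N\sim\mathbb E\,\mathrm{Poi}(U)$ and $N'\sim\mathbb E\,\mathrm{Poi}(U')$. The derivative of the acceptance probability in $\theta$ is $(1-\gamma)(\mathbb EG(N')-\mathbb EG(N))$.

Put $\Delta_k=G(k)-2G(k+1)+G(k+2)$. Then $G(j)$ is an affine function plus $\sum_{k\ge0}\Delta_k(j-k-1)_+$. Since the means agree,
$$\mathbb EG(N')-\mathbb EG(N)=\sum_{k\ge0}\Delta_kA_k,\qquad A_k=\mathbb E(N'-k-1)_+-\mathbb E(N-k-1)_+.$$

For $k\ge R$, use $|\Delta_k|\le2n$ and $|A_k|\le e^B2^{-k-1}$. The latter follows from $t_+\le2^t$ and $\mathbb E2^N,\mathbb E2^{N'}\le e^B$. These terms total less than $0.01$.

For $k<R$, equality of the means gives $A_k=\mathbb E(k+1-N')_+-\mathbb E(k+1-N)_+$. So $|A_k|\le R\eta$.

To bound $\Delta_k$, let $\pi$ be the law $\mathrm{Poi}(k+1)$ and set
$$S_i(j)=\mathbf 1_{x_i=k+1}\,\frac{\mathbf 1_{j=k}-2\cdot\mathbf 1_{j=k+1}+\mathbf 1_{j=k+2}}{\pi(j)},$$
with $S_i=0$ for symbols of fixed rate. These functions satisfy the orthogonality conditions of Lemma 7. Stirling's formula gives $|S_i|\le6\sqrt R$, so we may take $\alpha=12R$. Applying the lemma given the rates,
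$$\frac\gamma R|\Delta_k|\le\Big|\mathbb E\Big[\mathbf 1_{\rm accept}\sum_iS_i(N_i)\Big]\Big|\le17R\sqrt M.$$
Summing over $k<R$ and integrating over $\theta$ proves the theorem. ∎

### 3.6 Proof of Lemma 7

Let $W_t$ be the state and $N(t)$ the counts at time $t$. Together they form a Markov process. For a function $f$ of its final value, let $f_t$ be the conditional expectation of $f$, viewed as a function of the value at time $t$. Let $D_{i,a}f_t$ be the change in $f_t$ caused by an arrival of $(i,a)$.

The backward equation reads $\partial_tf_t=-\sum_{i,a}x_{i,a}D_{i,a}f_t$. Differentiating $\mathbb E[f_tg_t]$ and using $D(fg)=fDg+gDf+DfDg$ gives
$$\operatorname{Cov}(f,g)=\int_0^1\sum_{i,a}x_{i,a}\,\mathbb E[D_{i,a}f_t\cdot D_{i,a}g_t]\,dt. \tag{5}$$
The functions below grow at most linearly, which justifies the differentiation.

Take $g=\sum_iS_i(N_i)$ and $f=\mathbb E[g\mid W]$. Then $D_{i,a}f_t$ depends only on $W_t$. On the other hand,
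$$H_{i,a}:=D_{i,a}g_t=\mathbb E[D_aS_i(N_i)\mid N_i(t)]$$
depends only on $N_i(t)$ and is bounded by $\|D_aS_i\|_\infty$. It has mean zero whenever $x_{i,a}>0$, because
$$x_{i,a}\,\mathbb ED_aS_i(N_i)=\mathbb E[S_i(N_i)(N_{i,a}-x_{i,a})]=0.$$

Pinsker's inequality now gives
$$\mathbb E\big[\mathbb E[H_{i,a}\mid W_t]^2\big]\le2\|D_aS_i\|_\infty^2\,I(N_i(t);W_t).$$
The $N_i(t)$ are independent, so these mutual informations sum to at most the entropy of $W_t$, which is at most $M$. Hence, for every $t$,
$$\sum_{i,a}x_{i,a}\,\mathbb E\big[\mathbb E[H_{i,a}\mid W_t]^2\big]\le2M\alpha^2.$$

In (5) we may replace $H_{i,a}$ by $\mathbb E[H_{i,a}\mid W_t]$. Applying Cauchy–Schwarz, and then (5) to the pair $(f,f)$, we get
$$\mathbb Ef^2=\operatorname{Cov}(f,g)\le\sqrt{\mathbb Ef^2}\,\sqrt{2M\alpha^2}.$$
This proves the lemma. ∎

## A Optimality for all additive properties

We prove Theorem 4. Set
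$$B=C(\varepsilon^{-2}+\ln n),\qquad\Lambda=CR^5\sqrt M,\qquad K=\lceil C\Lambda^2B^2/\varepsilon^2\rceil,\qquad s=400(m+K),$$
with $R$ as in Theorem 8. Put $\tau=s/n$ and $g(x)=s\varphi(x/s)$, extended to a 1-Lipschitz function on $[0,\infty)$. If $\tau\ge\varepsilon^{-2}$, the statistic $g$ has bias at most $\sqrt{n/s}\le\varepsilon$ and we are done. So assume $\tau<\varepsilon^{-2}$.

**Claim.** *There is a function $h$, equal to an affine function plus a function bounded by $\Lambda$, with $|\mathbb Eh(\mathrm{Poi}(x))-g(x)|\le100\varepsilon(x+\tau)$ on $[0,B]$.*

*Proof.* Suppose not. Separation in $C[0,B]$, with the norm $\sup|f(x)|/(x+\tau)$, gives a signed measure $\sigma$ that annihilates affine functions and satisfies
$$\int(x+\tau)\,d|\sigma|=\frac\tau2,\qquad\int g\,d\sigma\ge50\varepsilon\tau+\Lambda\Big\|\int\mathrm{Poi}(x)\,d\sigma(x)\Big\|_1.$$
Complete $\sigma_+$ and $\sigma_-$ to probability laws by adding mass at zero. Since $\int g\,d\sigma\le\tau$, Theorem 8 applies with $\eta=\tau/\Lambda$. With $\gamma=\tau/(4R)$, every $O(M)$-bit automaton has advantage less than $1/2$.

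Use these priors on $n-1$ symbols. Fix the last rate, which is at least $s/2$, so that the expected total rate is $s$. Both $\sum_ix_i$ and $\sum_ig(x_i)$ have variance at most $Rs$. So with probability at least $0.98$, $F(p)$ is within $2\varepsilon$ of $\frac1s\mathbb E\sum_ig(x_i)$. These expectations differ between the two priors by more than $6\varepsilon$. The assumed estimator then contradicts the reduction. ∎

Evaluating the claim at $x=0$ and $x=1$ shows that $|h(0)|\le100\varepsilon\tau$ and that $h$ has sensitivity $O(\Lambda)$. Subtract $h(0)$ from $h$. With two colors, both drawn from $p$, define
$$h^*(j,j')=\begin{cases}h(j)&\text{if }j\le2B\text{ and }j'\le B/2,\\ g(j)&\text{otherwise.}\end{cases}$$
This statistic vanishes at zero and has sensitivity $O(\Lambda B)$.

Let $N\sim\mathrm{Poi}(x)$. By Poisson tail bounds, up to an error $\Lambda Be^{-\Omega(B)}\le1/n$, the mean of $h^*$ at rate $x$ is:

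- $\mathbb Eh(N)$, if $x\le B/4$;
- a convex combination of $\mathbb Eh(N)$ and $\mathbb Eg(N)$, if $B/4<x\le B$;
- $\mathbb Eg(N)$, if $x>B$.

For $x\ge B/4$ we have $|\mathbb Eg(N)-g(x)|\le\sqrt x\le\varepsilon x$. The bias at each symbol is therefore $O(\varepsilon(x+\tau)+1/n)$, and the total bias is $O(\varepsilon s)$. Lemma 5 completes the proof. ∎
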